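\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\title[The new doomsday conjecture at large primes]{The new doomsday conjecture holds on the $3$-line, and generically on every line, at large primes.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{conjecture}[prop]{Conjecture}
\newtheorem*{introA}{Theorem \ref{thm generic}}
\newtheorem*{introB}{Theorem \ref{thm 3-line}}
\newtheorem*{introC}{Theorem \ref{thm products}}
\theoremstyle{definition}
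\newtheorem{remark}[prop]{Remark}
\begin{document}
\begin{abstract}
Minami's new doomsday conjecture predicts that, on each line of the Adams spectral sequence, no sufficiently high Frobenius twist survives. We prove the conjecture on the $3$-line for all but finitely many primes $p$. On every line, again for all but finitely many $p$, we prove it in all degrees whose lowest nonzero base $p$ digit is isolated. We also show that, for fixed $k$ and large $p$, no product of $k$ odd-primary Kervaire classes other than $b_0^k$ survives. The proofs treat the Frobenius as a formal variable, and transport a differential from a deformation over the sphere spectrum.
\end{abstract}
\maketitle

\section{Introduction.}\label{intro}

Let $p$ be an odd prime, and let $A$ be the mod $p$ Steenrod algebra. The Frobenius map of the dual of $A$ induces an operation
\[ P^0\colon \Ext_A^{s,t}(\Fp,\Fp)\to \Ext_A^{s,pt}(\Fp,\Fp)\]
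on the $E_2$-page of the Adams spectral sequence for the sphere. Its iterates sort each line of the $E_2$-page into families, such as the Hopf classes $h_i$ on the $1$-line and the Kervaire classes $b_i$ on the $2$-line. In 1995, Minami \cite{minami1} proposed that every such family eventually dies:
\begin{conjecture}[The new doomsday conjecture]\label{ndc}
For each $s\geq 1$ there is an integer $N$ such that no nonzero element of $(P^0)^N\Ext_A^{s,*}(\Fp,\Fp)$ survives the Adams spectral sequence.
\end{conjecture}
The same conjecture is made at $p=2$, with $Sq^0$ in place of $P^0$. Its first cases are well-known theorems:
\begin{itemize}
\item The case $s=1$ is the Hopf invariant one theorem \cite{adams}, \cite{liulevicius}.
\item The case $s=2$ comes down to the Kervaire invariant problem. For $p\geq 5$ it follows from \cite{mrw} and Ravenel's theorem \cite{ravenelarf}, and for $p=2$ it was completed by Hill, Hopkins and Ravenel \cite{hhr}. A solution of the $3$-primary Kervaire problem is given in the recent preprint \cite{openai}.
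\item For $s\geq 3$, Minami \cite{minami2} proved an analogue for classes which lift through the iterated transfer. Burklund and Xu \cite{bx} disposed of the family $h_j^3$ at $p=2$.
\end{itemize}
We know of no odd prime, and no $s\geq 3$, for which Conjecture \ref{ndc} is proved in the literature.

Many families support short differentials, like the Hopf classes. The difficulty lies with those which, like the Kervaire classes, do not. Ravenel showed that \emph{every} lift of $b_i$ to the Adams--Novikov $E_2$-page supports a differential when $i\geq 1$ and $p\geq 5$, and to do so he used the complete calculation of the Adams--Novikov $2$-line. No such calculation is available on the higher lines.

In this paper we show that, at large primes, one can do without it. Write $q=2p-2$. The main results are:
\begin{introA}
Fix $s\geq 1$. There is an integer $M$ such that, for each sufficiently large prime $p$, there is an integer $N_0$ with the following property. If $D=cp^N+D''$ with $0<c<p$, $N\geq N_0$ and $D''$ a nonnegative multiple of $p^{N+M}$, then no nonzero element of $\Ext_A^{s,qD}(\Fp,\Fp)$ survives.
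\end{introA}
\begin{introB}
For all sufficiently large primes $p$, Conjecture \ref{ndc} is true for $s=3$.
\end{introB}
\begin{introC}
Fix $k\geq 1$. For all sufficiently large primes $p$, each product $b_{j_1}\cdots b_{j_k}$ is nonzero, and it does not survive unless $j_1=\dots=j_k=0$.
\end{introC}
We do not settle Conjecture \ref{ndc} in full. For $s\geq 4$ and large $p$, Theorem \ref{thm generic} reduces it to the degrees whose two lowest nonzero digits are less than $M$ places apart. The hypothesis $N\geq N_0$ cannot be dropped, since Cohen's classes $h_0b_j$ survive \cite{cohen}.

Our treatment of the Frobenius in Section \ref{review} is taken from Salch's proof \cite{salch} that Ravenel's May spectral sequence collapses at large primes, and our overall strategy resembles his. Salch replaces the Frobenius by a formal symbol $\sigma$, and obtains an integral deformation whose differentials are known. He then shows that, for large $p$, the deformation accounts for all the classes of interest. His deformation has no differentials, while ours has one that we can use. The steps are these:
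\begin{itemize}
\item In Section \ref{review} we grade the May spectral sequence by polynomials in $\sigma$. In cohomological degrees less than $p$, setting $\sigma=p$ loses no information.
\item In Section \ref{digits} we bound the digits of the degrees in which the algebraic Novikov $E_1$-page can be nonzero. The bounds are independent of $p$.
\item In Section \ref{rigidity} we deduce that, at a large but bounded chromatic height, an Adams--Novikov class is determined by its image on the Adams $E_2$-page. This takes the place of the calculation of the Adams--Novikov $s$-line, and it plays the part of Salch's surjectivity lemma.
\item In Section \ref{deformation} we make the Frobenius invertible, deform to the sphere spectrum, and find the first differential of the deformation.
\item In Section \ref{detection} we evaluate that differential on formal $\mathbb{Z}_p[\zeta_p]$-modules. The theorems follow in Sections \ref{main} and \ref{products}.
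\end{itemize}
Detection by formal $\mathbb{Z}_p[\zeta_p]$-modules is Ravenel's idea \cite{ravenelarf}; we use the whole moduli stack of them rather than one point. Inverting $Sq^0$ was studied by Palmieri \cite{palmieri}. Bounds on digits appear, for other problems, in \cite{wood} and \cite{pss}, and ultraproducts were brought into chromatic homotopy theory in \cite{bss}.

\subsection{Conventions.}
\begin{itemize}
\item ``Degree $D$'' means internal degree $qD$. Thus $v_i$ and $t_i$ have degree $\theta_i=(p^i-1)/(p-1)$. The shift $\Sigma$ raises degree by one, and the Frobenius twist $M^{(1)}$ of a comodule multiplies degrees by $p$.
\item The digit of $D$ in position $v$ is the coefficient of $p^v$ in its base $p$ expansion, and $\|D\|$ is the sum of the digits. It satisfies $\|D+D'\|\leq\|D\|+\|D'\|$.
\item We write $I=(p,v_1,v_2,\dots)$ and $I_n=(p,v_1,\dots,v_{n-1})$ in $BP_*$. For an invariant ideal $J$, we write $E^{s,D}(J)=\Ext^{s,qD}_{BP_*BP}(BP_*,BP_*/J)$.
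\item Cobar complexes $C^\bullet$ are regarded as cosimplicial rings. The letter $F$ denotes the map induced on cohomology by the Frobenius.
\item The symbol $\doteq$ means equality up to a nonzero scalar.
\end{itemize}

\section{Review of the May and algebraic Novikov spectral sequences.}\label{review}

A reference for the spectral sequences in this section is \cite[chapters 3 and 4]{green}. Let $\Gamma=BP_*BP/I=\Fp[t_1,t_2,\dots]$, with coproduct $\Delta(t_i)=\sum_j t_j\otimes t_{i-j}^{p^j}$, and let $\Gamma_m$ be the Hopf subalgebra $\Fp[t_1,\dots,t_m]$. For a $\Gamma$-comodule $M$, write $H^{s,D}(M)=\Ext_\Gamma^{s,qD}(\Fp,M)$, and write $H^{s,D}=H^{s,D}(\Fp)$. The \emph{Thom reduction} is the map $E^{s,D}(J)\to H^{s,D}$ given by reduction modulo $I$.

The associated graded ring of the $I$-adic filtration on $BP_*$ is $Q=\Fp[q_0,q_1,\dots]$, with $q_i$ in degree $\theta_i$ and coaction $q_i\mapsto\sum_j q_j\otimes t_{i-j}^{p^j}$. Let $Q^k$ be its part of polynomial degree $k$, and let $Q_n^k$ be the image of $Q^k$ in $Q/(q_0,\dots,q_{n-1})$. Relabelling the variables gives
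\begin{equation}\label{twist} Q_n^k\cong\Sigma^{k\theta_n}(Q^k)^{(n)}.\end{equation}
The algebraic Novikov spectral sequence has $E_1$-page $\bigoplus_kH^{*,*}(Q^k)$, its differential $d_r$ raises $k$ by $r$, and it converges to $E^{*,*}(0)$. We also have
\begin{equation}\label{ce}\Ext_A^{s,t}(\Fp,\Fp)\cong\bigoplus_kH^{s-k,(t-k)/q}(Q^k).\end{equation}
The image of $P^0$ lies in the summand $k=0$, on which $P^0=F$.

\begin{lemma}\label{lift}
Let $1\leq s<q$. Then $\Ext_A^{s,qD}(\Fp,\Fp)=H^{s,D}$. A nonzero surviving element of this group is the Thom reduction of an Adams--Novikov permanent cycle in $E^{s,D}(0)$.
\end{lemma}
\begin{proof}
In \eqref{ce} we have $t\equiv k$ modulo $q$ and $0\leq k\leq s$. This gives the first claim, and shows that no Adams differential hits $H^{s,D}$. A homotopy class detected in $H^{s,D}$ has Adams--Novikov filtration at most $s$ and congruent to $s$ modulo $q$, hence equal to $s$. Now use the map from the Adams--Novikov spectral sequence to the Adams spectral sequence.
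\end{proof}

For a cosimplicial commutative $\Fp$-algebra $B^\bullet$, let $\beta\colon H^s(B^\bullet)\to H^{s+1}(B^\bullet)$ be the connecting map of the Witt vector sequence $0\to B^\bullet\to W_2(B^\bullet)\to B^\bullet\to0$. It is natural, it commutes with $F$, and $\beta h_i\doteq b_i$, where $h_i=[t_1^{p^i}]$. The formula $(a_0,a_1)\mapsto a_0^p+pa_1$ defines a map of cosimplicial rings $W_2(C^\bullet(\Gamma))\to C^\bullet(BP_*)/I^2$. Hence, in the algebraic Novikov spectral sequence,
\begin{equation}\label{d1} d_1(Fy)\doteq q_0\,\beta y\qquad\text{for }y\in H^{*,*}.\end{equation}
The class $b_i$ is a permanent cycle there, since it is the Thom reduction of the Bockstein of $[t_1^{p^{i+1}}]\in E^{1,*}((p))$.

The May spectral sequence for $\Gamma$ has $E_1$-page $\Lambda(h_{i,j})\otimes\Fp[b_{i,j}]$, where $i\geq1$ and $j\geq0$. For $\Gamma_m$ one keeps the generators with $i\leq m$. The Frobenius raises $j$ by one. Following \cite{salch}, we represent the Frobenius by a formal variable $\sigma$: give both $h_{i,j}$ and $b_{i,j-1}$ the \emph{formal degree}
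\[\sigma^j+\sigma^{j+1}+\dots+\sigma^{i+j-1}\in\mathbb{Z}[\sigma].\]
The actual degree is obtained by setting $\sigma=p$.

\begin{lemma}\label{may}
The following hold in cohomological degrees at most $p-2$.
\begin{enumerate}
\item If $\|D\|\leq m$, then $\Ext_{\Gamma_m}^{*,qD}(\Fp,\Fp)\to H^{*,D}$ is bijective.
\item If $p^{N+1}$ divides $D$, then $F^N\colon H^{*,D/p^N}\to H^{*,D}$ is bijective.
\item If $0\leq D'<p^l$ and $p^{l+1}$ divides $D''\geq0$, then the product $H^{*,D'}\otimes H^{*,D''}\to H^{*,D'+D''}$ is bijective.
\item If $0<c<p$ and $N\geq1$, then $h_Nb_{N-1}^{c-1}$ and $b_{N-1}^c$ form a basis of $H^{*,cp^N}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The formal degree of a monomial of cohomological degree less than $p$ has all its coefficients less than $p$. These coefficients are therefore the digits of its actual degree. So in (1) the monomial involves only generators with $i\leq m$, and in (2) it involves only $N$-fold twists. In (3) the digit in position $l$ is zero, so each generator in the monomial lies wholly below or wholly above position $l$. In each case we have a map of filtered complexes which is bijective on $E_1$ in cohomological degrees less than $p$, and the claim follows. In (4) the only monomials are the two listed, and both are represented by cocycles.
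\end{proof}

\section{Bounds on digits which are independent of the prime.}\label{digits}

For a $\Gamma$-comodule $M$, let $\supp_s(M)$ be the set of $D$ such that $H^{j,D}(M)\neq0$ for some $j\leq s$. Put $V=Q^1$. A \emph{tensor comodule of length $d$} is a comodule $V^{(j_1)}\otimes\dots\otimes V^{(j_d)}$, with all $j_i\geq0$.

Let $\bar\Gamma=\Gamma/(t_1^p,t_2^p,\dots)$, and write $\bar H^b(M)=\Ext_{\bar\Gamma}^b(\Fp,M)$. We will use the Cartan--Eilenberg spectral sequence
\begin{equation}\label{lhs}\Ext^a_{\Fp[t_1^p,t_2^p,\dots]}(\Fp,\bar H^b(M))\Rightarrow H^{a+b}(M).\end{equation}
A filtration quotient $\Sigma^cL^{(1)}$ of $\bar H^b(M)$ can contribute to $\supp_s(M)$ only elements of $c+p\cdot\supp_{s-b}(L)$. Put $W=V/q_0\cong\Sigma V^{(1)}$. The generators of $\bar\Gamma$ are primitive, and
\begin{equation}\label{frobker}\bar H^b(\Fp)\cong\bigoplus_{b'+2w=b}\Lambda^{b'}(W)\otimes S^w(W^{(1)}).\end{equation}

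\begin{lemma}\label{bounded}
Let $T$ be a tensor comodule of length at most $d$, and let $p>d+s$. Then $\|D\|\leq(d+s)(d+2s)$ for every $D\in\supp_s(T)$.
\end{lemma}
\begin{proof}
Write $T=V^{\otimes a}\otimes T'^{(1)}$. Only finitely many $q_i$ and $t_i$ matter in a given degree, so we may treat $W$ as finite-dimensional. The group scheme $\Spec\Gamma$ acts on $V$ through $\Pi=\Hom(W,\Fp q_0)\rtimes GL(W)$, and it maps $\Spec\bar\Gamma$ isomorphically onto the Frobenius kernel of $\Hom(W,\Fp q_0)$. So $\bar H^b(V^{\otimes a})$ is a $\Pi$-module.

Filter $V^{\otimes a}$ by the number $a-i$ of tensor factors equal to $q_0$. By \eqref{frobker}, each composition factor of $\bar H^b(V^{\otimes a})$ is a $GL(W)$-subquotient of
\[W^{\otimes(i+b')}\otimes(W^{(1)})^{\otimes w},\qquad i\leq a,\quad b'+2w=b.\]
For $b\leq s$, both exponents are less than $p$. This module is then semisimple, by Steinberg's tensor product theorem, so the subquotient is a direct summand.

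If $b=0$ and $a\geq1$, then $i=a$ does not occur. Indeed, an invariant tensor is killed by the derivations $q_0\,\partial/\partial q_j$ for $j\geq1$. Looking at the terms with exactly one $q_0$ shows that its component in $W^{\otimes a}$ is zero.

By \eqref{lhs}, each $D\in\supp_s(T)$ thus has the form $c+pD'$, where $c=i+b'+pw$ and $D'\in\supp_{s-b}(T'')$ for a tensor comodule $T''$. The length of $T''$ exceeds that of $T$ by at most $b$, and it is strictly less than that of $T$ if $b=0$ and $c\neq0$. Repeat until the degree is zero. The length never exceeds $d+s$. At most $s$ steps have $b>0$, and at most $d+s$ steps have $b=0$ and $c\neq0$. Each step has $\|c\|\leq d+s$.
\end{proof}

We need a version of this for $Q^k$ which is uniform in $k$.

\begin{lemma}\label{unbounded}
For all $s,d\geq0$ there is a constant $C$ with the following property. Let $p>C$, $k\geq1$ and $n\geq0$, and let $T$ be a tensor comodule of length at most $d$. Then every $D\in\supp_s((Q^k)^{(n)}\otimes T)$ is a sum $D_0+D_1$ of nonnegative integers with $D_0\leq p^{n+C}k$ and $\|D_1\|\leq C$.
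\end{lemma}
\begin{proof}
We use induction on $s$. Note that $T$ has a finite filtration with quotients $\Sigma^cT'^{(1)}$, where $0\leq c\leq d$ and $T'$ is a tensor comodule of length at most $d$.

\emph{Reduction to $n=0$.} If $n\geq1$, then $\bar\Gamma$ coacts trivially on $(Q^k)^{(n)}\otimes T'^{(1)}$. By \eqref{lhs} and \eqref{frobker}, we get $D=c+c'+pD'$ with $0\leq c'\leq ps$ and $D'\in\supp_{s-b}((Q^k)^{(n-1)}\otimes T'')$, where $T''$ has length at most $d+b$. Repeat this $n$ times. For large $p$ the accumulated shifts total at most $p^{n+1}$, and we are left with the case $n=0$, with $d+s$ in place of $d$.

\emph{The cohomology of $\b\Gamma$ with coefficients in $Q$.} The complex computing $\bar H^*(Q)$ is the tensor product, over $\Fp[q_0]$ and for $i\geq1$, of the periodic complexes on $\Fp[q_0,q_i]$ with differentials $q_0\partial_i$ and $(q_0\partial_i)^{p-1}$, where $\partial_i=\partial/\partial q_i$. The $i$th complex is the direct sum of $\Fp[q_0,q_i^p]$, in cohomological degree zero, and two-term complexes $\Fp[q_0]\to\Fp[q_0]$ whose differential is a unit times $q_0$ or $q_0^{p-1}$. Hence
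\[\bar H^0(Q^k)\cong(Q^{\floor{k/p}})^{(1)},\qquad q_0^{p-1}\bar H^b(Q)=0\ \text{ for }b>0.\]

\emph{The case $n=0$.} If $k\leq s$, then $Q^k$ is a summand of $V^{\otimes k}$, and Lemma \ref{bounded} applies. Otherwise write $D=c+D'$ with $0\leq c\leq d$, and choose a nonzero class $x\in H^{j,D'}(Q^k\otimes T'^{(1)})$ with $j\leq s$. Put $e=(p-1)s$. Multiplication by $q_0^{p-1}$ is zero on the rows $b>0$ of \eqref{lhs}, so $q_0^ex$ comes from the row $b=0$. There are two cases.
\begin{enumerate}
\item If $q_0^ex\neq0$, then $D'\in p\cdot\supp_s(Q^{k_1}\otimes T')$, where $k_1=s+\floor{(k-s)/p}$.
\item If $q_0^ex=0$, then $x$ comes from $H^{j-1}((Q^{k+e}/q_0^eQ^k)\otimes T'^{(1)})$. By \eqref{twist}, we get $D'\in k'+\supp_{s-1}((Q^{k'})^{(1)}\otimes T'^{(1)})$ for some $k'$ with $k<k'\leq pk$.
\end{enumerate}
In case (1), repeat the argument. After $l$ repetitions, $k$ has been replaced by $k_l=s+\floor{(k-s)/p^l}$. A further step is needed only if $p^l\leq k-s$, and then $p^lk_l\leq pk$. So the shifts $c$, weighted by their powers of $p$, total at most $2dk$. The process ends either with $k_l\leq s$, where Lemma \ref{bounded} applies, or in case (2). In case (2) we have $p^lk'\leq p^2k$, and the inductive hypothesis for $s-1$ finishes the proof.
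\end{proof}

\begin{prop}\label{window}
For each $s$ there is a constant $C\geq s+3$ such that the following hold for all $p>C+1$.
\begin{enumerate}
\item If $D\in\supp_s(\Fp)$, then $\|D\|\leq C$.
\item Let $n\geq1$ and $d,k\geq0$, and let $\ell=d+k\theta_n$ be the lowest degree in $\Sigma^dQ_n^k$. Suppose that $0\leq K<\ell$, $D\geq0$ and $K+D\in\supp_s(\Sigma^dQ_n^k)$. Then $D$ has a nonzero digit in some position $v$ such that
\[p^{v-C-1}\leq\ell<K+p^{v+1}.\]
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) is a case of Lemma \ref{bounded}. For part (2), note that $\theta_n\geq p^{n-1}$. So \eqref{twist} and the two lemmas give $K+D=D_0+D_1$, with $\ell\leq D_0\leq p^C\ell$ and $\|D_1\|\leq C$, for a suitable $C$. Then $D-D_1=D_0-K$ is positive. Let $v$ be the highest position in which the digits of $D$ and $D_1$ differ. The digit of $D$ there is nonzero, and
\[p^{v-1}\leq p^v-Cp^{v-1}\leq D_0-K<p^{v+1}.\qedhere\]
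\end{proof}

\section{The Thom reduction is rigid at large primes.}\label{rigidity}

For the rest of the paper, fix $s\geq1$ and the constant $C$ of Proposition \ref{window}, and assume that
\[ m=C,\qquad n=C^2+5C+1,\qquad p>n.\]
Let $J=(p,v_1^{i_1},\dots,v_{n-1}^{i_{n-1}})$ be an ideal all of whose initial segments are invariant. Modulo $I_{m+1}$, the coproducts of $t_1,\dots,t_m$ in $BP_*BP$ are those of $\Gamma_m$. If $p^N\geq i_j$ for all $j$, we therefore have maps of cosimplicial rings
\[C^\bullet(\Gamma_m)\longrightarrow C^\bullet(BP_*)/I_{m+1}\xrightarrow{\ x\mapsto x^{p^N}\ }C^\bullet(BP_*)/J.\]
So, for $z\in\Ext^s_{\Gamma_m}(\Fp,\Fp)$, we may regard $F^Nz$ as an element of $E^{s,*}(J)$. The same holds for any initial segment of $J$ with at least $m+1$ generators.

\begin{theorem}\label{thm rigid}
There is an integer $N_J$, equal to zero if $J=I_n$, with the following property. Let $N\geq N_J$ and $z\in\Ext^s_{\Gamma_m}(\Fp,\Fp)$, and suppose that $F^Nz$ has degree $D$ with $\|D\|\leq C$. If $\tilde x\in E^{s,D}(0)$ and $F^Nz$ have the same image in $H^{s,D}$, then they have the same image in $E^{s,D}(J)$.
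\end{theorem}
\begin{proof}
For $1\leq l\leq C+1$, put $n_l=m+1+(l-1)(C+4)$, so that $n_{C+1}=n$. Let $J_l$ be generated by the first $n_l$ generators of $J$, and let $\varepsilon_l=\tilde x-F^Nz\in E^{s,D}(J_l)$. Suppose that $\varepsilon_{C+1}\neq0$. Then every $\varepsilon_l$ is nonzero, and so has a finite $I$-adic filtration $k_l$. The Thom reduction of $\varepsilon_l$ is zero, and $\varepsilon_l$ maps to $\varepsilon_{l+1}$, so
\[1\leq k_1\leq k_2\leq\dots\leq k_{C+1}.\]

The part of $Q/(q_0,q_1^{i_1},\dots,q_{n_l-1}^{i_{n_l-1}})$ of polynomial degree $k_l$ has nonzero $H^{s,D}$. It has a finite filtration with quotients $\Sigma^dQ_{n_l}^{k_l-k'}$, where $k'$ and $d$ are the polynomial degree and the degree of a nonzero monomial in $q_1,\dots,q_{n_l-1}$. Here $k'\leq d\leq k'\theta_{n_l}$. Also $k'$ is bounded in terms of $J$, and $k'=0$ if $J=I_n$. One of these quotients has nonzero $H^{s,D}$, and its lowest degree $\ell$ satisfies
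\[\ell>0,\qquad (k_l-k')p^{n_l-1}\leq\ell<k_lp^{n_l}.\]

By Proposition \ref{window}(2) with $K=0$, the number $D$ has a nonzero digit in a position $v_l$ with $p^{v_l-C-1}\leq\ell<p^{v_l+1}$. Since $p^N$ divides $D$, we have $v_l\geq N$. So $k'\leq p^{v_l+2-n_l}$ once $N$ is large in terms of $J$. Therefore
\[v_l-C-1<n_l+\log_pk_l<v_l+3.\]
The middle term grows by at least $C+4$ when $l$ grows by one. Hence $v_1<v_2<\dots<v_{C+1}$, and $D$ has $C+1$ nonzero digits. This contradicts $\|D\|\leq C$.
\end{proof}

\section{A spherical deformation with invertible Frobenius.}\label{deformation}

For a perfect $\Fp$-algebra $B$, let $\Sph_B$ be Lurie's ring of spherical Witt vectors \cite[Example 5.2.7]{elliptic}. It is a $p$-complete $\mathbb{E}_\infty$-ring, flat over $\Sph_p$ and functorial in $B$, with $\pi_0\Sph_B=W(B)$. We need its universal property among $\mathbb{E}_2$-rings.

\begin{lemma}\label{etale}
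Let $R$ be an $\mathbb{E}_2$-ring with $p$-complete homotopy groups. Then the space of $\mathbb{E}_2$-maps $\Sph_B\to R$ is equivalent to the set of ring maps $W(B)\to\pi_0R$.
\end{lemma}
\begin{proof}
We may assume that $R$ is connective. Its Postnikov tower consists of square-zero extensions by $p$-complete modules \cite[Corollary 7.4.1.28]{ha}. So it suffices to show that the $\mathbb{E}_2$-cotangent complex $L$ of $\Sph_B$ has $L/p=0$. By \cite[Theorem 7.3.5.1]{ha}, $\Sigma^2L$ is the cofiber of $THH(\Sph_B)\to\Sph_B$. On mod $p$ homology this map is $HH_*(B/\Fp)\to B$, which is an isomorphism because $B$ is perfect. As $L$ is bounded below, $L/p=0$.
\end{proof}

The spectrum $BP$ is an $\mathbb{E}_4$-ring \cite{bm}, so $BP^{\wedge\bullet+1}$ is a cosimplicial $\mathbb{E}_2$-ring. Given a cosimplicial perfect $\Fp$-algebra $B^\bullet$, form the cosimplicial spectrum
\[X^\bullet(B)=\Sph_{B^\bullet}\wedge BP^{\wedge\bullet+1}\wedge\Sph/p.\]
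The $E_2$-page of its Bousfield--Kan spectral sequence is $H^*(B^\bullet)\otimes E^{*,*}((p))$. The second factor is $\Fp$ in degree $0$. In degree $1$ it has basis $v_1,h_0$. The first possible differential on $x\in H^j(B^\bullet)$ thus has the form
\begin{equation}\label{theta}d_{2p-1}(x)=\Theta(x)h_0+\Theta'(x)v_1,\qquad\Theta(x)\in H^{j+q}(B^\bullet).\end{equation}
The operation $\Theta$ is natural in $B^\bullet$. A product on $\Sph/p$ makes the spectral sequence multiplicative, so $\Theta$ is a derivation, up to sign.

Write $H^*(C_p;\Fp)=\Lambda(e_1)\otimes\Fp[e_2]$, with monomial basis $e_j\in H^j(C_p;\Fp)$. It is the cohomology of the cosimplicial perfect ring $\Fp^{C_p^\bullet}$.

\begin{lemma}\label{p1}
For $0<c<p$ we have $\Theta(e_{2c})\doteq e_{2c+q}$.
\end{lemma}
\begin{proof}
The group $H^{2p}(K(\mathbb{Z}/p,2);\Fp)$ is spanned by the $p$th power of the fundamental class. So there is a scalar $\lambda$ such that $\Theta(x)=\lambda x^p$ for every $2$-dimensional class $x$ on a levelwise finite simplicial set. As $\Theta$ is a derivation, it suffices to show that $\lambda\neq0$.

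Let $x$ generate $H^2(\mathbb{C}P^p;\Fp)$. The only nonzero group in stem $-3$ of its spectral sequence is spanned by $x^ph_0$. If $\lambda=0$, then $x$ is a permanent cycle, so it lifts to a stable map $\mathbb{C}P^p\to\Sigma^2\Sph/p$. This is impossible, since $P^1x=x^p\neq0$.
\end{proof}

\section{Detection by formal $\mathbb{Z}_p[\zeta_p]$-modules.}\label{detection}

Let $\zeta=\zeta_p$ and $\pi=\zeta-1$. Consider the Hopf algebroid which classifies typical formal $\mathbb{Z}_p[\zeta]$-modules over $\Fp$-algebras, and their strict isomorphisms; see \cite[appendix 2]{green} and \cite{ravenelA}. It has the form $(\Oh,\Oh[t_1,t_2,\dots])$, where $\Oh=\Fp[w_1,w_2,\dots]$ and $w_i$ has degree $\theta_i$. Writing $G$ for the universal formal module, we have
\[[\pi](x)={\sum_{i\geq1}}^Gw_ix^{p^i},\qquad{\sum_{i,j}}^Gt_i\,\eta_R(w_j)^{p^i}={\sum_{i,j}}^Gw_i\,t_j^{p^i}.\]
Since $p$ is a unit times $\pi^{p-1}$, the ideal $I_{p-1}$ maps to zero in $\Oh$. It follows that
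\begin{equation}\label{etaR}\eta_R(w_1)=w_1,\qquad\eta_R(w_2)=w_2+w_1t_1^p-w_1^pt_1.\end{equation}
Put $\mathfrak n=(w_1,w_2,\dots)$. Reducing the Hopf algebroid modulo $\mathfrak n$ gives $\Gamma$, and $\mathfrak n^k/\mathfrak n^{k+1}\cong Q_1^k$. For an invariant ideal $\mathfrak a\subseteq\Oh$, let $Y_{\mathfrak a}^\bullet$ be the cobar complex of $\Oh/\mathfrak a$.

The element $\zeta$ acts as a strict automorphism of order dividing $p$, and it commutes with all isomorphisms of formal modules. Its coordinates $t_i$ lie in $\mathfrak n$, and its coordinate $t_1$ is $\pm w_1$. Since $n\leq p-1$, composing isomorphisms with the powers of $\zeta$ defines a map of cosimplicial rings
\[\rho\colon C^\bullet(BP_*)/I_n\to Y_{\mathfrak a}^\bullet\otimes\Fp^{C_p^\bullet}.\]
On cohomology, we have
\begin{equation}\label{rho}\rho(h_i)=h_i\otimes1\pm w_1^{p^i}\otimes e_1,\qquad\rho(b_{i-1})\doteq\beta h_{i-1}\otimes1\pm w_1^{p^i}\otimes e_2.\end{equation}

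\begin{theorem}\label{criterion}
There is an integer $N_1$ with the following property. Let $N\geq N_1$ and $z\in\Ext^s_{\Gamma_m}(\Fp,\Fp)$, and suppose that the image of $F^Nz$ on the Adams $E_2$-page is nonzero and survives. Let $\mathfrak a$ be an invariant ideal, and write $\rho(F^Nz)=\sum_ju_j\otimes e_j$ with $u_j\in H^{s-j}(Y_{\mathfrak a}^\bullet)$. If $c\geq1$ and $u_j=0$ for all $j>2c$, then $w_1u_{2c}=0$.
\end{theorem}
\begin{proof}
Suppose not. Then there are counterexamples $(z_N,\mathfrak a_N)$ for all $N$ in some infinite set, and we may take them to share one value $c\leq s/2$. Let $\U$ be a nonprincipal ultrafilter on that set.

By \cite{hs}, there is a generalized Moore spectrum $Z$, with a map $\Sph/p\to Z$, such that $BP_*Z=BP_*/J$ for an ideal $J$ as in Section \ref{rigidity}. By Lemma \ref{lift}, Proposition \ref{window}(1) and Theorem \ref{thm rigid}, for large $N$ the class $F^Nz_N\in E^{s,*}(J)$ is the image of a permanent cycle for the sphere. It is therefore a permanent cycle in the Adams--Novikov spectral sequence of $Z$.

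Let $\Sph[u^{\pm1}]=\bigvee_{k\in\mathbb{Z}}S^{2k}$ be the $\mathbb{E}_2$-ring of \cite[section 3.5]{rotation}, and form the ultraproduct
\[R^\bullet=\prod\nolimits_\U\left(\Sph[u^{\pm1}]\wedge BP^{\wedge\bullet+1}\right).\]
This is a cosimplicial $\mathbb{E}_2$-ring with even homotopy groups. Using powers of $u$, we identify $\pi_0R^\bullet$ with the ultrapower of the ungraded cosimplicial ring $C^\bullet(BP_*)$. The Bousfield--Kan spectral sequence of $R^\bullet\wedge Z$ is the ultrapower of a sum of shifted copies of the Adams--Novikov spectral sequence of $Z$. In particular its $E_2$- and $E_{2p-1}$-pages agree.

Let $\hat R^\bullet$ be the levelwise Bousfield localization of $R^\bullet$ at $Z$. It is a cosimplicial $\mathbb{E}_2$-ring, and $\hat R^\bullet\wedge Z\simeq R^\bullet\wedge Z$. Since $p,v_1,\dots,v_{n-1}$ is a regular sequence, $\pi_*\hat R^\bullet$ is the $I_n$-adic completion of $\pi_*R^\bullet$; see \cite[section 7]{hovey}.

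For an $\Fp$-algebra $S$, let $S^\flat$ be the inverse limit of $S$ along the Frobenius. Write $x\mapsto\bar x$ for the projection $S^\flat\to S$. Put $B^\bullet=(\pi_0R^\bullet/I_n)^\flat$. The projection lifts uniquely to a map $W(B^\bullet)\to\pi_0\hat R^\bullet$. By Lemma \ref{etale}, this is induced by a map $\Sph_{B^\bullet}\to\hat R^\bullet$. Multiplying, we get a map of cosimplicial spectra
\begin{equation}\label{comparison}X^\bullet(B)\to R^\bullet\wedge Z.\end{equation}

Represent each $z_N$ by a cocycle, denoted by the same letter. The elements $(z_N^{p^{N-j}})_N$, for $j\geq0$, together form a cocycle in $B^s$. Call its class $\xi$. Under \eqref{comparison}, $\xi$ maps to $(F^Nz_N)_N$, because the $p^j$th power of an element modulo $I_n$ is well defined modulo $J$ for large $j$. This image supports no $d_{2p-1}$. Apply \eqref{theta} and reduce modulo $I_n$, which kills $v_1$. We find that
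\begin{equation}\label{relation}h_0\cdot\overline{\Theta(\xi)}=0\qquad\text{in }\prod\nolimits_\U E^{*,*}(I_n).\end{equation}

The maps $\rho$ induce a map from $B^\bullet$ to $(\prod_\U Y_{\mathfrak a_N}^\bullet)^\flat\otimes\Fp^{C_p^\bullet}$. It sends $\xi$ to a class $\sum_{j\leq s}U_j\otimes e_j$, where $\bar U_j$ is the sequence of the classes $u_j$. Since $\Theta$ is a natural derivation, $\rho$ sends $\overline{\Theta(\xi)}$ to
\[\sum_{j\leq s}\pm\overline{\Theta(U_j)}\otimes e_j+\sum_{j\leq2c}\pm\bar U_j\otimes\Theta(e_j).\]
Now $2c+q>s$. So, by Lemma \ref{p1}, the highest basis element which can occur here is $e_{2c+q}$, and its coefficient is a nonzero multiple of $\bar U_{2c}$. Multiply by $\rho(h_0)$, using \eqref{rho}. By \eqref{relation}, the coefficient of $e_{2c+q+1}$ in the product is zero. That is, $w_1\bar U_{2c}=0$. So $w_1u_{2c}=0$ for $\U$-almost all $N$, a contradiction.
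\end{proof}

\section{The conjecture in generic degrees, and on the $3$-line.}\label{main}

\subsection{Generic degrees.}

\begin{lemma}\label{kunneth}
Let $0<K<p^{N+1}$, let $p^{N+C+4}$ divide $D''\geq0$, and let $\mathfrak a=\mathfrak n^{K+1}$. Suppose that $j\leq s$, and that $y\in\Ext^{j,qD''}_{\Gamma_m}(\Fp,\Fp)$ has nonzero image in $H^{j,D''}$. Then $w_1^Ky\neq0$ in $H^j(Y_{\mathfrak a}^\bullet)$.
\end{lemma}
\begin{proof}
We have $\|D''\|\leq C=m$, so Lemma \ref{may}(1) applies. For a comodule $L$ over the Hopf algebroid of Section \ref{detection}, consider the product of cobar complexes
\[C^{*,K}(L)\otimes C^{*,D''}(\Gamma_m)\to C^{*,K+D''}(L).\]
Call $L$ \emph{good} if the cone of this map has no cohomology in degrees at most $s$. Extensions of good comodules are good. Since $w_1^K$ is a nonzero invariant of $\Oh/\mathfrak a$, it suffices to show that $\Oh/\mathfrak a$ is good.

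Start from its filtration with quotients $Q_1^k$, for $0\leq k\leq K$. Whenever a quotient $\Sigma^dQ_r^k$ has $k\geq1$ and lowest degree $\ell\leq K$, refine it by the powers of $q_r$. The new quotients are $\Sigma^{d+(k-k')\theta_r}Q_{r+1}^{k'}$, for $0\leq k'\leq k$. Their lowest degrees are $\ell+k'p^r\leq(p+1)K$. The process stops, because $\theta_r\leq K$ at each refinement. It leaves quotients of two kinds.

Those of the first kind are $\Sigma^d\Fp$ with $d\leq K$. They are good by Lemma \ref{may}(3). Those of the second kind have lowest degree $\ell$ with $K<\ell<p^{N+3}$, so the source of the product map is zero. If the target had cohomology in some degree at most $s$, then Proposition \ref{window}(2) would give a nonzero digit of $D''$ in a position $v<N+C+4$. There is no such digit, so these quotients are good too.
\end{proof}

\begin{theorem}\label{thm generic}
Fix $s\geq 1$. There is an integer $M$ such that, for each sufficiently large prime $p$, there is an integer $N_0$ with the following property. If $D=cp^N+D''$ with $0<c<p$, $N\geq N_0$ and $D''$ a nonnegative multiple of $p^{N+M}$, then no nonzero element of $\Ext_A^{s,qD}(\Fp,\Fp)$ survives.
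\end{theorem}
\begin{proof}
Take $M=C+4$ and $N_0=\max(N_1+1,C+2)$. Suppose that $x\in H^{s,D}$ is nonzero and survives. Then $\|D\|\leq m$, by Proposition \ref{window}(1). Write $h=h_N$ and $b=b_{N-1}$. By Lemma \ref{may},
\[x=b^cy_0+hb^{c-1}y_1,\]
where $y_0,y_1\in H^{*,D''}$ are images of $(N+M-1)$-fold twists of classes for $\Gamma_m$. We use the same letters for those twists. In particular $x$ is the image of a class $F^{N-1}z$.

Suppose first that $y_0=0$. Proposition \ref{window}(2) shows that $H^{s,D}(Q_1^1)=0$, since $N>C+1$. So $q_0\colon H^{s+1,D}\to H^{s+1,D}(Q^1)$ is injective. By Lemma \ref{lift}, $x$ is a cycle in the algebraic Novikov spectral sequence. By \eqref{d1} and the Leibniz rule, it follows that $b^cy_1+hb^{c-1}y'=0$ for some $y'\in H^{*,D''}$. Parts (3) and (4) of Lemma \ref{may} now give $y_1=0$, contrary to $x\neq0$.

So $y_0\neq0$. Put $K=cp^N+1$ and $\mathfrak a=\mathfrak n^{K+1}$. The coordinates of $\zeta$ lie in $\mathfrak n$, and $p^{N+M-1}>K$, so $\rho(y_i)=y_i\otimes1$. By \eqref{rho}, the class $\rho(F^{N-1}z)$ has $u_j=0$ for $j>2c$, and $u_{2c}\doteq w_1^{K-1}y_0$. Theorem \ref{criterion} gives $w_1^Ky_0=0$. This contradicts Lemma \ref{kunneth}.
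\end{proof}

\subsection{The $3$-line.}
Now let $s=3$ and $\mathfrak a=0$. By Liulevicius's calculation \cite{liulevicius}, $H^{2,*}$ has a basis consisting of the classes $b_i$ and the classes $F^iy$, where $i\geq0$ and $y$ is one of
\begin{equation}\label{list}h_0h_j\ \ (j\geq2),\qquad g_0=[t_1|t_2+\tfrac12t_1^2|t_1^p],\qquad k_0=[t_2|t_1^p+\tfrac12t_1|t_1^{2p}].\end{equation}
These basis elements have distinct degrees. We regard each $y$ as a class for $\Gamma_m$.

\begin{lemma}\label{calculation}
Let $y$ be in the list \eqref{list}, and let $i\geq1$. Then $\rho(F^{i-1}\beta y)$ has $u_3=0$ and $w_1u_2\neq0$.
\end{lemma}
\begin{proof}
Write $\rho(y)=y_0\otimes1+y_1\otimes e_1+y_2\otimes e_2$. We have $\beta y_2=0$, since the Teichm\"uller lift of an invariant is invariant. Also $\beta(y_j\otimes e_j)=\beta y_j\otimes e_j\pm Fy_j\otimes\beta e_j$. Hence $u_3=0$ and $u_2\doteq F^iy_1$. If $y$ is represented by the cocycle $f$, then $y_1$ is represented, up to sign, by $g\mapsto f(\zeta,g)-f(g,\zeta)$.

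Let $y$ be $g_0$ or $k_0$. Evaluate at the formal module with $w_1=1$ and $w_j=0$ for $j>1$, and at its automorphism $g=1+\pi^2$. This has $t_1(g)=0$ and $t_2(g)=\pm1$, while $t_1(\zeta)=\pm1$. So $f(\zeta,g)-f(g,\zeta)=\pm1$. A $1$-coboundary vanishes on automorphisms, so $w_1F^iy_1\neq0$.

Let $y=h_0h_j$, and put $l=i+j$. By \eqref{rho}, $w_1u_2$ is a nonzero multiple of the class of $w_1(w_1^{p^i}t_1^{p^l}-w_1^{p^l}t_1^{p^i})$. By \eqref{etaR}, this cocycle is $\eta_R(\phi)-\phi$, where
\[\phi=w_1^{1+p^i+p^l}\sum_{r=i}^{l-1}\left(w_2/w_1^{p+1}\right)^{p^r}\in w_1^{-1}\Oh.\]
Over $\bar{\mathbb{F}}_p$, formal modules with the same nonzero value of $w_1$ are strictly isomorphic \cite[section 1]{drinfeld}. So the invariants of $w_1^{-1}\Oh$ are $\Fp[w_1^{\pm1}]$. If the cocycle were a coboundary over $\Oh$, then $\phi$ would lie in $\Oh+\Fp[w_1^{\pm1}]$. But the term $r=l-1$ of $\phi$ is $w_2^{p^{l-1}}w_1^{1+p^i-p^{l-1}}$, whose exponent of $w_1$ is negative.
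\end{proof}

\begin{theorem}\label{thm 3-line}
For all sufficiently large primes $p$, Conjecture \ref{ndc} is true for $s=3$.
\end{theorem}
\begin{proof}
Suppose that $x\in H^{3,D}$ is nonzero and survives, and let $\nu$ be the $p$-adic valuation of $D$. We will derive a contradiction when $\nu$ exceeds a bound depending only on $p$.

Let $\tilde x\in E^{3,D}(0)$ be given by Lemma \ref{lift}. For $\lambda=1+p$, the strict isomorphism $\lambda\cdot[\lambda^{-1}](x)$ is a natural isomorphism from a formal group law to its rescaling by $\lambda$. So multiplication by $\lambda^{(p-1)D}$ is the identity on $E^{3,D}(0)$. Hence $p^{\nu+1}\tilde x=0$, and $q_0^{\nu+1}x$ is a boundary in the algebraic Novikov spectral sequence.

For large $\nu$ we have $\nu+1<p^{\nu-C-1}$. Then Proposition \ref{window}(2) gives $H^{j,D}(Q_1^k)=0$ for $j\leq3$ and $1\leq k\leq\nu+1$. So
\[q_0^k\colon H^{j,D}\to H^{j,D}(Q^k)\]
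is bijective for $j\leq3$ and $k\leq\nu+1$. In particular $q_0^{\nu+1}x$ is nonzero, and so some class $q_0^k\bar y$, with $\bar y\in H^{2,D}$, supports a nonzero differential. The classes $b_i$ are permanent cycles. Therefore $H^{2,D}$ is spanned by $F^\nu y$, for some $y$ in the list \eqref{list}.

Let $x_0\in H^{3,D}$ be the image of $F^{\nu-1}\beta y$. If $x_0$ were zero, then Theorem \ref{thm rigid}, applied to the zero class and to $J=I_n$, would give $\rho(F^{\nu-1}\beta y)=0$. This contradicts Lemma \ref{calculation}, so $x_0\neq0$. By \eqref{d1}, we have $d_1(q_0^kF^\nu y)\doteq q_0^{k+1}x_0\neq0$ for every $k\leq\nu$. So every boundary in $H^{3,D}(Q^{\nu+1})$ is a multiple of $q_0^{\nu+1}x_0$, and $x\doteq x_0$. For $\nu>N_1$, Theorem \ref{criterion} with $c=1$ now contradicts Lemma \ref{calculation}.
\end{proof}

\begin{remark}
The bound $p>C^2+5C+1$ is effective, although we have not tried to make it small. The integer $N_1$ comes from an ultrafilter argument, and our proof gives no value for it.
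\end{remark}

\section{Products of Kervaire classes.}\label{products}

Theorem \ref{thm rigid} holds for all $N\geq0$ when $J=I_n$. So it says something about the first members of a family as well.

\begin{theorem}\label{thm products}
Fix $k\geq 1$. For all sufficiently large primes $p$, each product $b_{j_1}\cdots b_{j_k}$ is nonzero, and it does not survive unless $j_1=\dots=j_k=0$.
\end{theorem}
\begin{proof}
Take $s=2k$ and $z=b_{j_1}\cdots b_{j_k}\in\Ext^s_{\Gamma_m}(\Fp,\Fp)$. Its degree $D$ has $\|D\|=k\leq C$. Let $E$ be Morava $E$-theory of height $p-1$, with maximal ideal $\mathfrak m$. Let $G\supseteq C_p$ be a finite subgroup of the Morava stabilizer group of order $p(p-1)^2$. The composite
\[E^{s,D}(0)\to H^s(G;E_{qD})\to H^s(C_p;E_{qD}/\mathfrak m)\]
factors through $E^{s,D}(I_n)$. Each $b_j$ has nonzero image in $H^2(C_p;E_*/\mathfrak m)$, because $t_1$ is nonzero on a generator of $C_p$; see \cite{ravenelarf}. So $z$ has nonzero image. By Theorem \ref{thm rigid}, every $\tilde x\in E^{s,D}(0)$ whose Thom reduction is the image of $z$ has nonzero image in $H^s(G;E_{qD})$. In particular $\tilde x=0$ is not such a class, so $z$ is nonzero in $H^{s,D}$.

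We now use the calculation of Hopkins and Miller \cite[Theorem 2.1]{nave}. In positive cohomological degrees, $H^*(G;E_*)$ agrees with
\[\mathbb{F}_{p^{p-1}}[\Delta^{\pm1},\beta_1]\otimes\Lambda(\alpha_1).\]
Here $\alpha_1$, $\beta_1$ and $\Delta$ have cohomological degrees $1$, $2$ and $0$, and degrees $1$, $p$ and $p(p-1)$. In the homotopy fixed point spectral sequence, $\alpha_1$ and $\beta_1$ are permanent cycles, and the first differential is $d_{2p-1}(\Delta)\doteq\alpha_1\beta_1^{p-1}$.

The image of $\tilde x$ is thus a nonzero multiple of $\beta_1^k\Delta^l$, where $l=\sum_i\theta_{j_i}$. Modulo $p$, the exponent $l$ is the number of $i$ with $j_i\geq1$. If that number is positive, then $d_{2p-1}(\beta_1^k\Delta^l)\neq0$. So no such $\tilde x$ is a permanent cycle, and Lemma \ref{lift} finishes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{adams}
J.~F. Adams.
\newblock On the non-existence of elements of Hopf invariant one.
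\newblock {\em Ann. of Math. (2)}, 72:20--104, 1960.

\bibitem{bss}
T.~Barthel, T.~M. Schlank, and N.~Stapleton.
\newblock Chromatic homotopy theory is asymptotically algebraic.
\newblock {\em Invent. Math.}, 220:737--845, 2020.

\bibitem{bm}
M.~Basterra and M.~A. Mandell.
\newblock The multiplication on $BP$.
\newblock {\em J. Topol.}, 6:285--310, 2013.

\bibitem{bx}
R.~Burklund and Z.~Xu.
\newblock The Adams differentials on the classes $h_j^3$.
\newblock arXiv:2302.11869.

\bibitem{cohen}
R.~L. Cohen.
\newblock Odd primary infinite families in stable homotopy theory.
\newblock {\em Mem. Amer. Math. Soc.}, 30(242), 1981.

\bibitem{drinfeld}
V.~G. Drinfeld.
\newblock Elliptic modules.
\newblock {\em Math. USSR-Sb.}, 23:561--592, 1974.

\bibitem{hhr}
M.~A. Hill, M.~J. Hopkins, and D.~C. Ravenel.
\newblock On the nonexistence of elements of Kervaire invariant one.
\newblock {\em Ann. of Math. (2)}, 184:1--262, 2016.

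\bibitem{hs}
M.~J. Hopkins and J.~H. Smith.
\newblock Nilpotence and stable homotopy theory. II.
\newblock {\em Ann. of Math. (2)}, 148:1--49, 1998.

\bibitem{hovey}
M.~Hovey and N.~P. Strickland.
\newblock Morava $K$-theories and localisation.
\newblock {\em Mem. Amer. Math. Soc.}, 139(666), 1999.

\bibitem{liulevicius}
A.~Liulevicius.
\newblock The factorization of cyclic reduced powers by secondary cohomology operations.
\newblock {\em Mem. Amer. Math. Soc.}, 42, 1962.

\bibitem{rotation}
J.~Lurie.
\newblock Rotation invariance in algebraic $K$-theory.
\newblock Preprint, 2015.

\bibitem{ha}
J.~Lurie.
\newblock {\em Higher algebra}.
\newblock 2017.

\bibitem{elliptic}
J.~Lurie.
\newblock Elliptic cohomology II: orientations.
\newblock Preprint, 2018.

\bibitem{mrw}
H.~R. Miller, D.~C. Ravenel, and W.~S. Wilson.
\newblock Periodic phenomena in the Adams--Novikov spectral sequence.
\newblock {\em Ann. of Math. (2)}, 106:469--516, 1977.

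\bibitem{minami1}
N.~Minami.
\newblock The Adams spectral sequence and the triple transfer.
\newblock {\em Amer. J. Math.}, 117:965--985, 1995.

\bibitem{minami2}
N.~Minami.
\newblock The iterated transfer analogue of the new doomsday conjecture.
\newblock {\em Trans. Amer. Math. Soc.}, 351:2325--2351, 1999.

\bibitem{nave}
L.~S. Nave.
\newblock The Smith--Toda complex $V((p+1)/2)$ does not exist.
\newblock {\em Ann. of Math. (2)}, 171:491--509, 2010.

\bibitem{openai}
OpenAI.
\newblock The Kervaire invariant problem at the prime three.
\newblock Preprint, github.com/openai/math, 2026.

\bibitem{palmieri}
J.~H. Palmieri.
\newblock The Lambda algebra and $Sq^0$.
\newblock arXiv:0903.4975.

\bibitem{pss}
B.~J. Parshall, L.~L. Scott, and D.~I. Stewart.
\newblock Shifted generic cohomology.
\newblock {\em Compos. Math.}, 149:1765--1788, 2013.

\bibitem{ravenelarf}
D.~C. Ravenel.
\newblock The non-existence of odd primary Arf invariant elements in stable homotopy.
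\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 83:429--443, 1978.

\bibitem{ravenelA}
D.~C. Ravenel.
\newblock Formal $A$-modules and the Adams--Novikov spectral sequence.
\newblock {\em J. Pure Appl. Algebra}, 32:327--345, 1984.

\bibitem{green}
D.~C. Ravenel.
\newblock {\em Complex cobordism and stable homotopy groups of spheres}.
\newblock Academic Press, Orlando, FL, 1986.

\bibitem{salch}
A.~Salch.
\newblock Ravenel's May spectral sequence collapses immediately at large primes.
\newblock arXiv preprint, December 2023.

\bibitem{wood}
R.~M.~W. Wood.
\newblock Steenrod squares of polynomials and the Peterson conjecture.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 105:307--309, 1989.

\end{thebibliography}
\end{document}
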